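# The largest disc covered by a planar random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_n$ be the radius of the largest disc, with arbitrary centre, covered by the first $n$ steps of simple random walk on $\mathbb Z^2$. Dembo, Peres and Rosen showed that $R_n=n^{1/4+o(1)}$. We prove that the exact order is $n^{1/4}(\log n)^{-1/8}$, and that the normalised radius converges in law. The limit is a Fréchet law of index $8$ with a random scale, given by the total mass of critical Brownian multiplicative chaos.

## 1. Introduction

The extremes of planar random walk are governed by Bessel processes. By the Ray–Knight theorem, the square root of the local time on concentric circles is a zero-dimensional Bessel process, indexed by the logarithm of the radius. Heavily visited points correspond to paths that rise linearly, and points that are covered last to paths that fall linearly. This article treats a problem of Révész in which both occur at once.

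Let $(S_j)$ be simple random walk on $\mathbb Z^2$, write $B(z,r)$ for the open Euclidean disc, and set
$$R_n:=\sup\{r:\ B(z,r)\cap\mathbb Z^2\subset\{S_0,\dots,S_n\}\text{ for some }z\in\mathbb R^2\}.$$
Let $Z\in(0,\infty)$ be the total mass of the critical multiplicative chaos of a planar Brownian motion run for unit time, see Section 2.3.

**Theorem 1.1.** *There is a constant $\kappa\in(0,\infty)$ such that, for every $y>0$,*
$$\lim_{n\to\infty}\mathbb P\Big(R_n\le y\,\frac{n^{1/4}}{(\log n)^{1/8}}\Big)=\mathbb E\big[\exp(-\kappa Zy^{-8})\big].$$

**Remark 1.2.** The exponents come from a balance. Put $m=\log r$ and $k=\log(\sqrt n/r)$. The largest square-root local time of a circle of radius $r$ is about $2k-\log k$. The value needed to cover its interior is about
$$b(m):=2m-\tfrac12\log m .$$
The two agree up to $O(1)$ exactly when $r^8\asymp n^2/\log n$.

By monotonicity, the theorem can also be read as a statement about waiting times.

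**Corollary 1.3.** *If $T_r$ is the first time at which some disc of radius $r$ is covered, then $\mathbb P(T_r>t\,r^4\sqrt{\log r})\to\mathbb E[\exp(-\kappa Zt^2/4)]$ for every $t>0$.*

Révész [13] asked for the size of $R_n$, and Dembo, Peres and Rosen [6] found the exponent $1/4$. Collin and Popov [4] have recently studied deviations of the covered radius at the level of exponents. To our knowledge, no correction to the exponent was known.

The two sides of the balance have been studied separately. For thick points, Rosen [14] proved tightness of the Brownian maximum, and Jego [8] constructed the critical chaos and conjectured that it governs the most visited site. Chiarini and Powell [3] obtained sharp barrier estimates for Bessel bridges with limit laws of this kind in view, and their paper is our starting point. For cover times, tightness on the sphere is due to Belius, Rosen and Zeitouni [1]. Limit laws were proved by Louidor and Saglietti [10] in wired domains, and by Zhou [15] and Dembo, Rosen and Zeitouni [7] on the torus. We need the convergence of the whole unvisited set in a wired disc. This is closely related to [10], and Section 4 proves it directly in the form required.

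We follow the truncated moment method of Bramson, Ding and Zeitouni [2]. Level sets of harmonic functions on the cable graph make the Bessel description exact. The main difficulty is that a circle of radius $r$ is crossed about $(\log n)^2$ times, so that neighbouring scales cannot be decoupled one excursion at a time. We compare the *unordered* family of excursions with an independent one, an idea found in [5], using the soft local times of Popov and Teixeira [11]. Our comparison holds conditionally on the radial history, and can therefore be combined with barrier estimates.

## 2. Preliminaries

We use the following conventions.

- $C,c$ are positive constants that may change, and $f\lesssim g$ means $f\le Cg$.
- $w(d):=\lceil d^{1/30}\rceil$, and $w_0$ is a large fixed integer.
- The walk is embedded in Brownian motion on the cable graph, in which each edge of $\mathbb Z^2$ is a unit segment. We call this *the motion*.

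We use standard discrete potential theory [9] and one-dimensional Brownian theory [12] freely.

### 2.1. Local times of level sets

Let $\psi$ be the potential kernel, linear on edges, scaled and shifted so that $\psi(z)=\log|z|+O(|z|^{-2})$. We normalise the local time field $L$ so that the Green function $g_D(x,\cdot)$ of a bounded domain $D$ has singularity $-2\psi(\cdot-x)$.

The *soup* in $D$ with parameter $a$ is obtained by wiring $\partial D$ into one point, and running the motion from there until its local time there is $a^2$. Its law is $\mathbb P^D_a$. Its excursions form a Poisson process, and $\mathbb E L(z)=a^2$. A finite set is unvisited with probability $e^{-a^2\operatorname{cap}}$, where the capacity is taken with respect to $g_D$.

Call $D$ *round of radius $R$* if $B(z,R)\subset D\subset B(z,2R)$ for some $z$. We use two kinds of *depth function* about a vertex $x$.

- For the motion on the whole lattice, $h_x:=\log N-\psi(\cdot-x)$, where $N$ is a large scale.
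- For the wired motion in a round domain, and $x\in B(z,3R/4)$, put $m_x:=g_D(x,x)/2$ and $h_x:=g_D(x,\cdot)/2+k-m_x$. Here $k=\log R+O(1)$ is an integer. With $\log N:=k+\psi(0)$, this differs from the first formula by a harmonic function that is $O(|\cdot-x|/R)$ and is $C/R$-Lipschitz in $x$.

Let $D_x(t):=\{h_x>t\}$ and $C_x(t):=\{h_x=t\}$. When $t$ and $Ne^{-t}$ exceed a large constant, $D_x(t)$ is round and close to $B(x,Ne^{-t})$. We assume this of the discs below, and that the motion starts outside them. Let $\mu^x_t$ be the flux of $h_x$ through $C_x(t)$, normalised to be a probability measure, and put
$$X^x_t:=\Big(\int L\,d\mu_t^x\Big)^{1/2}.$$
We will often use the following properties.

**(B)** The depth of the motion is a time change of a linear Brownian motion, reflected at the ends of its range. We call this Brownian motion the *radial path*. Its local time at $t$ is $(X^x_t)^2$. Let $\mathcal O_x(t)$ be generated by the radial path with its excursions above $t$ erased. Stop the motion when $X_t^x$ reaches an $\mathcal O_x(t)$-measurable value $v$. Given $\mathcal O_x(t)$, the process $(X^x_{t+j})_{j\ge0}$ is then a zero-dimensional Bessel process from $v$. Its Laplace transform gives
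$$\mathbb P\big(\pm(X^x_{t+j}-v)\ge u\mid\mathcal O_x(t)\big)\le e^{-u^2/2j}.$$

**(S)** Start the motion from $\mu^x_t$. Given its radial path up to the hitting time of a level $t'$, its position at that time has law $\mu^x_{t'}$.

Indeed, the Green potential of $\mu_t^x$ between two levels is a piecewise linear function of $h_x$. The exit law on either level is thus proportional to the flux of $h_x$. The side of exit is independent of the starting point, so we can iterate over finer and finer sets of levels.

**(K)** Let $\nu$ be a probability measure and $\sigma=\|g_D\nu\|_\infty$. Under $\mathbb P^D_a$, the variable $(\int L\,d\nu)^{1/2}$ exceeds $a+u$ with probability at most $e^{-u^2/\sigma}$. It is below $a-u$ with probability at most $e^{-u^2/4\sigma}$.

Indeed, by Kac's formula the $p$-th moment of $\int L\,d\nu$ under the excursion measure is at most $p!\sigma^{p-1}$, with equality for $p=1$. Apply Campbell's formula and Chernoff's bound.

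### 2.2. Comparison with independent excursions

Fix $x$, $t$ and $w\ge w_0$. An *attempt* begins when the motion, coming from $C_x(t)$, hits $C_x(t+1)$, and ends when it returns to $C_x(t)$. If an attempt reaches $C_x(t+w)$, its portion between the first and last times on that circle is a *visit*.

Let $e_1,e_2,\dots$ be the visits. Let $\mathbf y_i=(y_i,y_i')$ be the first and last points on $C_x(t+1)$ of the attempt containing $e_i$. Let $\mathcal G$ be generated by the path with the pieces from $y_i$ to $y_i'$ erased, and $\mathcal H$ by the radial path with these attempts erased. Thus $\mathcal O_x(t)\subset\mathcal H\subset\mathcal G$.

Write $\Lambda$ and $\mathbf Q$ for the laws of $\mathbf y_1$ and $e_1$ when $y_1\sim\mu^x_{t+1}$. Write $\mathbb P^M$ for the law of the motion stopped at the end of the attempt containing $e_M$.

**Lemma 2.1.** *Given $\mathcal G$, the visits are independent, with densities $f(\mathbf y_i,\cdot)$ with respect to $\mathbf Q$, where*
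$$f(\mathbf y,e)=1+\varepsilon\sum_p\omega_p\,c_p(e)\chi_p(\mathbf y),\qquad\varepsilon=Ce^{-cw}.\tag{2.1}$$
*Here $(\omega_p)$ is a probability vector, $|c_p|,|\chi_p|\le1$ and $\int\chi_p\,d\Lambda=0$. Given $\mathcal H$, the sequence $(\mathbf y_i)$ is a Markov chain whose $j$-step transition laws are within $Ce^{-cj}$ of $\Lambda$ in total variation.*

*Proof.* Let $H(y,z)$ be the probability of leaving the annulus at $z\in C_x(t+w)$ when started from $y$, and put
$$u_z(y):=\frac{w\,H(y,z)}{\mu^x_{t+w}(z)\,(h_x(y)-t)}.$$
By (S), $u_z$ has mean one on each intermediate circle. It is a ratio of positive harmonic functions that vanish on $C_x(t)$, so Harnack's inequality bounds it on $C_x(t+w-1)$. By Harnack's inequality and the maximum principle, its oscillation on $\{t<h_x\le j\}$ shrinks by a constant factor whenever $j$ decreases by one. Hence $u_z=1+O(e^{-cw})$ on $\{t<h_x\le t+2\}$.

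The last exit decomposition and reversibility give the conditional independence. They also give $f(\mathbf y,e)=u_z(y)u_{z'}(y')/\mathsf n(\mathbf y)$ for a visit from $z$ to $z'$, with a normalising factor $\mathsf n=1+O(e^{-cw})$.

On $C_x(t+1)$, the function $u_z-1$ equals the harmonic function $(h_x-t)(u_z-1)$. Multiply the latter by a smooth cutoff, and expand it in a discrete Fourier series on a box of side comparable to $Ne^{-t}$. By the difference estimates for harmonic functions, the coefficient of $p\in\mathbb Z^2$ is $O(e^{-cw}(1+|p|)^{-3})$, uniformly in $z$. Interpolating along edges, multiplying out and absorbing $1/\mathsf n$ into the $\chi_p$ gives (2.1). We may centre the $\chi_p$ because $\int f(\cdot,e)\,d\Lambda=1$.

Conditioning on $\mathcal H$ preserves the Markov property, since the radial law of each piece does not depend on its starting point. By (S), the transitions preserve $\Lambda$. Given $y_i$, the law of $y_i'$ is proportional to $\mathsf n(y_i,\cdot)\mu^x_{t+1}$, which yields Doeblin's condition. ∎

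Suppose that the motion is stopped after a $\mathcal G$-measurable number $M$ of visits. Then
$$\text{given }\mathcal G,\text{ the visits have density }(1+O(\varepsilon))^M\text{ with respect to their law under }\mathbb P^M.\tag{2.2}$$
For $M$ independent visits, $(X^x_{t+w})^2/2w$ is Gamma$(M)$. Since $(1+\varepsilon)^Mz^{M-1}e^{-z}/(M-1)!\lesssim e^{\varepsilon z}$, every functional $F\geq0$ of $(X^x_j)_{j\ge t+w}$ satisfies
$$\mathbb E[F;\,X^x_{t+w}>0\mid\mathcal G]\lesssim\int_0^\infty e^{\varepsilon v^2}\,\mathbb E^{\mathrm{BES}(0)}_v[F]\,v\,dv.\tag{2.3}$$
When $M$ is large, we use the next lemma instead.

**Lemma 2.2.** *There is a coupling with i.i.d. visits $\tilde e_i\sim\mathbf Q$, independent of $\mathcal G$, with the following properties.*

*(i) For $1\le m\le M$, the set $\{e_i:i\le M\}$ contains $\{\tilde e_i:i\le M-m\}$ and is contained in $\{\tilde e_i:i\le M+m\}$, except with $\mathcal H$-conditional probability*
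$$\lesssim e^{-cm^2/\varepsilon^2M}+(M/m)e^{-cm}.$$

*(ii) Stop the motion when $X_t^x=v$, and let $0<\eta\le v$. Its visits lie between those of two nested soups in $D_x(t)$ with parameters $v\pm\eta$, except with $\mathcal O_x(t)$-conditional probability*
$$\lesssim e^{-c\eta^2/(\varepsilon w)^2}+(vw/\eta)e^{-cv\eta/w}.$$
*The family of soups is independent of $\mathcal O_x(t)$.*

*Proof.* Take a Poisson process of intensity $\mathbf Q\otimes du$ on visits and heights $u>0$, independent of $\mathcal G$. The soft local time construction [11, Section 4] realises $\{e_i:i\le M\}$ as the points under the graph of $\sum_{i\le M}\xi_if(\mathbf y_i,\cdot)$. Here the $\xi_i$ are i.i.d. standard exponentials, independent of $\mathcal G$. Let $\tilde e_i$ list the points by height.

By (2.1), this graph differs from the constant $\sum_{i\le M}\xi_i$ by at most
$$\Delta:=\varepsilon\sum_p\omega_p\Big|\sum_{i\le M}\xi_i\chi_p(\mathbf y_i)\Big|.$$
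Given $\mathcal H$, the Doob martingale of $\sum_i\chi_p(\mathbf y_i)$ has bounded increments and bounded initial value. Integrating out the $\xi_i$, and using the inequalities of Azuma and Jensen, gives $\mathbb E[e^{\lambda\Delta/\varepsilon}\mid\mathcal H]\lesssim e^{C\lambda^2M}$ for $0\le\lambda\le1/2$.

Outside an event of the probability stated in (i), we therefore have $\Delta\le m/8$ and $\sum_{i\le M}\xi_i\le2M$, and no interval of length $m/4$ in $[0,3M]$ contains more than $m$ heights. This proves (i).

The values $\lambda_i$ of $(X_t^x)^2$ at which visits occur form a Poisson process of rate $1/2w$. They are $\mathcal H$-measurable and independent of $\mathcal O_x(t)$. Hence $\{\tilde e_i:\lambda_i\le a^2\}$ are the visits of a soup with parameter $a$. Put $m=v\eta/4w$. Except with probability $Ce^{-cm}$, each of $((v-\eta)^2,v^2]$ and $(v^2,(v+\eta)^2]$ contains at least $m$ of the $\lambda_i$, and $[0,v^2]$ contains at most $v^2$. Now (ii) follows from (i). ∎

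We use these bounds in three situations.

- If $w=w_0$, the error in (ii) is $\lesssim e^{-c\eta^2}$. By monotonicity this holds for all $v,\eta$, with negative parameters read as zero.
- If $w=w(j)$ with $j$ large, $\eta=1$ and $v\ge j^3$, the error is at most $e^{-j^2}$.
- If $w=w(j)$ with $j$ large and fixed, the error is at most $e^{-j^2}$ when $\eta=\sqrt\varepsilon$ and $v\to\infty$. The same holds in (i) when $m=\sqrt{\varepsilon M}$ and $M\to\infty$.

**Lemma 2.3.** *Stop the motion when $X^x_t=v$, and condition on $\mathcal O_x(t)$. Consider vertices $y$ with $D_y(t')\subset D_x(t+w_0)$.*

*(i) We have $\mathbb P(|X^y_{t'}-v|\ge u)\lesssim e^{-cu^2/(t'-t)}$. If $t'-t$ is bounded, the same holds for the supremum over $y$.*

*(ii) Let $D_i=D_{y_i}(t')$, $i\le p$, be disjoint, and let $A_i$ be increasing events of the trace in $D_{y_i}(t'+w_0)$. Then*
$$\mathbb P\Big(\bigcap_iA_i\Big)\le\prod_i\mathbb P^{D_i}_{v+u}(A_i)+Cp\,e^{-cu^2/(t'-t)}.$$
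*For decreasing events, the same holds with $v-u$ in place of $v+u$.*

*Proof.* (i) By Lemma 2.2 it suffices to treat a soup in $D=D_x(t)$, with any parameter $a$. The first claim is then (K).

For the second, put $\nu=\mu^y_{t'}-\mu^{y'}_{t'}$ and $\delta=|y-y'|e^{t}/N$. The potential $g_D\mu^y_{t'}$ is $2\min(h_y,t')$ minus the harmonic extension of its boundary values. So $\|g_D\nu\|_\infty\lesssim\delta$ and $\|g_D|\nu|\|_\infty\lesssim1$. By Kac's formula, $\int L\,d\nu$ has second moment $O(\delta)$ for the killed motion from any starting point. Iterating with the strong Markov property gives it an exponential tail on the scale $\sqrt\delta$.

It has mean zero under $\mathbf Q$, so Bernstein's inequality bounds its $L^p$ norm in the soup by $C\sqrt\delta(a\sqrt p+p)$. For $p\ge8$, dyadic chaining bounds the $L^p$ norm of $\sup_y|(X^y_{t'})^2-a^2|$ by $C(a\sqrt p+p)$. Take $p=cu^2$.

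(ii) Two applications of Lemma 2.2(ii) remove the conditioning, at the cost of stopping at $v+2u/5$. By (i), we may then assume that every $X^{y_i}_{t'}$ is at most $v+3u/5$.

Apply Lemma 2.2 in each $D_i$. The visits to different discs are conditionally independent given the rest of the path, so the $p$ i.i.d. sequences can be chosen independent. Except with probability $Ce^{-cu^2}$, the number of terms needed from each is less than an independent Poisson variable of mean $(v+u)^2/2w_0$. Decreasing events are treated in the same way. ∎

We also record an elementary Poisson approximation.

**Lemma 2.4.** *Let the pairs $(W_i,Y_i)$ be independent given $\mathcal F$, with $W_i\in\{0,1,\dots\}$ and $0\le Y_i\le\delta$. Suppose that $\delta$, $\delta\,\mathbb E\sum Y_i$ and $\mathbb E\sum(W_i-1)_+$ tend to zero. Suppose also that*
$$\mathbb E[W_i\mid\mathcal F]=(1+o(1))\,\mathbb E[Y_i\mid\mathcal F]+r_i,$$
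*with a uniform $o(1)$ and $\mathbb E\sum|r_i|\to0$. Then $\mathbb P(\sum W_i=0)-\mathbb E e^{-\sum Y_i}\to0$.*

*Proof.* Up to errors whose sum vanishes in $L^1$, we have $\mathbb P(W_i\ge1\mid\mathcal F)=(1+o(1))\mathbb E[Y_i\mid\mathcal F]\le2\delta$. Multiply the complementary probabilities, and use $\mathbb E\operatorname{Var}(\sum Y_i\mid\mathcal F)\le\delta\,\mathbb E\sum Y_i$. ∎

In our applications, lattice lines cut a region into *blocks*, and $(W_i,Y_i)$ depends on the path inside the $i$-th block. Then $\mathcal F$ is generated by the path with its excursions into blocks erased, keeping their end points and the blocks entered.

### 2.3. Critical Brownian chaos

Let $\beta$ be planar Brownian motion from $0$, stopped at its exit time $\tau_D$ from a bounded simply connected domain $D$. Let $(X^x_\ell)^2$ be the local time of $-\log|\beta-x|$ at $\ell$, and put
$$F_\ell(X):=\sqrt\ell\,(2\ell-X)e^{2X-2\ell}.$$
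Jego [8, Theorem 1.1] proved that $F_\ell(X^x_\ell)\,dx$ converges weakly in probability to a measure $\mathcal M^D$ that is almost surely finite, non-zero and non-atomic. He also proved that $\ell e^{2X^x_\ell-2\ell}dx$ converges to a constant multiple of $\mathcal M^D$.

For a stopping time $T$, on the event $T\le\tau_D$, let $\mathcal M_T$ be the restriction of $\mathcal M^D$ to the complement of $\beta[T,\tau_D]$. The construction is local and points are polar, so enlarging $D$ does not change $\mathcal M_T$. Thus $\mathcal M_T$ is defined for every finite $T$ and increases with $T$. We set $Z:=\mathcal M_1(\mathbb R^2)$.

Comparison with small and large discs gives $0<Z<\infty$. Brownian scaling in the second normalisation gives
$$\mathcal M_t(\mathbb R^2)\overset d=t^2Z.\tag{2.4}$$
Finally, $\mathcal M_t$ charges at most countably many lines. By rotation invariance, it almost surely does not charge a given line.

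## 3. Proof of barrier estimates

We treat two settings together. Each has a set of *centres*, a notion of *success* and a *gap process* $G_t=G^x_t$.

**Setting I (unvisited vertices).** We take the soup in a round domain with parameter $a=b(k)+s$, where $s\le k$. The centres are the vertices of $B(z,R/2)$, and a centre is successful if it is unvisited. We put
$$\alpha=b(k)/k,\qquad G_t=X_t-\alpha(k-t).$$

**Setting II (covered discs).** Let $\rho,k\to\infty$ be integers such that $s:=b(\log\rho)-2k+\log k$ converges. Let $N=\rho e^k$, and let $r/\rho\to\zeta$, where $\zeta\in(2,3)$ is a constant chosen in Section 5.

Fix $\theta>2\theta'>0$, a multiple $K$ of $\theta$, and $1\le q\le\infty$. The *grid* consists of the lattice lines at multiples of $\lfloor\theta N\rfloor$. We stop the walk at the first time $\tau$ at which it has either passed $q$ times from one vertical grid line to another, or hit the boundary of the grid square approximating $[-KN,KN]^2$.

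Let $V$ be the set of points of $[-K,K]^2$ with both coordinates at distance at least $\theta'$ from $\theta\mathbb Z$. The centres are the points of $\rho\mathbb Z^2\cap NV$. A point $x\in\rho\mathbb Z^2$ is successful if some disc of radius $r$ centred in $x+[-\rho/2,\rho/2]^2$ is covered by time $\tau$. We put
$$\alpha=2-k^{-1}\log k,\qquad G_t=\alpha t+s-X_t.$$

The time $\tau$ is not radial, but this does not affect upper bounds. Choose $t$ so that $D_x(t)$ misses the grid, and then $w$ so large that $M$ visits have probability $O(4^{-M})$. By (2.2), the law of the visits to $D_x(t+w)$ is at most $C\sum_M2^{-M}\mathbb P^M$. We prove upper bounds under this mixture, for which (B) applies and $X_{t+w}$ has Gaussian tails.

In both settings, $k\to\infty$ before any other limit. Constants may depend on $\theta,\theta',K$ and on a lower bound for $s$. Let $t_0$ be a large constant and $A\ge A_0$ a large integer, and put
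$$d(t)=\min(t,k-t),\qquad\varphi(t)=A+d(t)^{1/20},\qquad\Theta=(1+|s|)e^{-\alpha s}.$$
Let $\mathcal B^x_t$ be the event that $G^x_j\ge-\varphi(j)$ for all integers $j\in[t_0,t]$. With $k'=k-3A$ in Setting I and $k'=k$ in Setting II, we have
$$\mathbb P(x\text{ successful}\mid\mathcal O_x(k'))\le C_Ae^{-3G_{k'}}.\tag{3.1}$$
In Setting I the left side equals $e^{-X_{k'}^2/6A}$. In Setting II this is Lemma 5.2, whose proof uses the present section only in Setting I.

By Girsanov's theorem, on $\{X_{t'}>0\}$ the law of $G$ on $[t,t']$ has density
$$\Big(\frac{X_t}{X_{t'}}\Big)^{1/2}e^{\alpha(G_{t'}-G_t)-\alpha^2(t'-t)/2}\;\Xi,\qquad\Xi=\mathbf 1_{\{X>0\}}\exp\Big(-\frac38\int_t^{t'}\frac{dj}{X_j^2}\Big)\le1,\tag{3.2}$$
with respect to Wiener measure.

Write $\mathbf E$ for expectation when $G$ is a Brownian motion and $G_{t_0}-s$ has uniformly Gaussian tails. Since $k^{t/k}\lesssim t$, we obtain
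$$\mathbb E[F]\lesssim t^{3/2}e^{-2t-\alpha s}\,\mathbf E[e^{\alpha G_t}F]\tag{3.3}$$
for functionals $F\ge0$ of the path up to time $t$ that vanish unless $X_t\ge k/t$ (Setting I) or $X_t\ge t$ (Setting II). In Setting I this restriction will always follow from a barrier. In Setting II, the event $\{X_t<t\}$ contributes only $O(e^{-3s-5t/2})$ to $\mathbb E e^{-3G_t}$, which is harmless in the estimates below. The tail bound in (B) also gives
$$\mathbb E e^{-\alpha G_t}\lesssim t^3e^{-2t-\alpha s}.\tag{3.4}$$

A Gaussian walk from $u$, killed below zero, has density $O((1+u)(1+v)T^{-3/2})$ at $v$ after $T$ steps. If it is instead killed below $-H-\min(j,T-j)^{1/20}$ at step $j$, with $H\ge1$, the density is
$$\lesssim(|u|+H)(|v|+H)\,T^{-3/2}.\tag{3.5}$$
To see this, decompose at the time $j$ of the minimum when it is below $-H$, as in [3, Section 4]. Apply the first bound on each side, and sum $\min(j,T-j)^{3/20}j^{-3/2}(T-j)^{-3/2}$ over $j$. The bound applies to the barrier $-\varphi$ on any interval, with $H$ the larger of the end values of $\varphi$.

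**Lemma 3.1.** *Let $\mathcal V$ be a set of centres that can be covered by $n_t$ sets of diameter $Ne^{-t}$. The probability that $t$ is the first integer for which some $\mathcal B_t^x$, $x\in\mathcal V$, fails is $\lesssim n_t\Theta e^{-2t-\varphi(t)}$. In particular, $\mathcal B_k^x$ holds for all centres except with probability $O(\Theta e^{-A})$.*

*Proof.* Pick $x\in\mathcal V$ in one of the covering sets, and put $t'=t-w_0-3$. By Lemma 2.3(i), a failure in this set at time $t$ has probability $\lesssim e^{-3(G^x_{t'}+\varphi(t))}$ given $\mathcal O_x(t')$.

If $t$ is the first failure, then $\mathcal B^x_{t'}$ holds. In Setting I a failure also requires $\alpha(k-t)>\varphi(t)$, so that $X_{t'}\ge k/t'$. By (3.3) and (3.5), the expectation of our bound on $\mathcal B^x_{t'}$ is $\lesssim\Theta e^{-2t}\varphi(t)^2e^{-\alpha\varphi(t)}$. For $t'\le t_0$, use the Gaussian tails directly. ∎

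Given large integers $\ell,J$, call a centre *good* if $G_t\ge d(t)^{1/20}$ for all integers $t\in[\ell,k-J]$, if $G_{k-J}\in[J^{1/3},J^{2/3}]$, and if
$$G_\ell\ge\ell^{1/3},\qquad X_\ell\ge2\ell-\ell^{2/3}.\tag{3.6}$$

**Lemma 3.2.** *We have $\mathbb P(x\text{ successful},\mathcal B^x_k)\le C_A\Theta e^{-2k}$. If we also require that $x$ is not good, then $C_A$ can be replaced by a quantity that tends to zero as $\ell,J\to\infty$ with $A$ fixed.*

*Proof.* The first bound follows from (3.1), (3.3) and (3.5) at time $k'$.

For the second, apply (3.5) on both sides of a time $t$. For $z\ge\varphi(t)$, the condition $G_t\le z$ costs a factor $C_A\varphi(t)^2z^3d(t)^{-3/2}$. With $z=\varphi(t)$ this is $O_A(d(t)^{-5/4})$, which is summable. With $z=d(t)^{1/3}$ it is $O_A(d(t)^{-2/5})$.

The remaining failures are $X_\ell<2\ell-\ell^{2/3}$ and $G_{k-J}>J^{2/3}$. Use Gaussian tails on the short initial or final interval, and (3.5) on the rest. They cost factors $C_Ae^{-c\ell^{1/3}}$ and $C_Ae^{-cJ^{1/3}}$. ∎

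**Lemma 3.3.** *Condition on $G_\ell=u\le k^{1/4}$, and suppose that (3.6) holds. For the Bessel process, the density of $G_{k-J}$ at $v\in[J^{1/3},J^{2/3}]$ on the good event is*
$$(1+o(1))\sqrt{\frac2\pi}\,\frac{uv}{k^{3/2}}\Big(\frac{X_\ell}{X_{k-J}}\Big)^{1/2}e^{\alpha(v-u)-\alpha^2(k-J-\ell)/2},$$
*uniformly, as $k\to\infty$ and then $\ell,J\to\infty$.*

*Proof.* By reflection, the density of Brownian motion killed at zero is asymptotic to $\sqrt{2/\pi}\,uvk^{-3/2}$. In view of (3.2), it suffices to consider Brownian paths that are positive at integer times. We must show that those which go below $d(t)^{1/20}$ in some interval $[t,t+1]$, or for which $\Xi$ is not $1-o(1)$, contribute $o(uvk^{-3/2})$.

An oscillation larger than $d(t)^{1/20}$ in $[t,t+1]$ costs a factor $Ce^{-cd(t)^{1/10}}$. For $\ell+\ell^{3/5}\le t\le k/2$, the event $G_t\le2t^{1/20}$ costs $Ct^{3/20}(t-\ell)^{-3/2}$, and the sum of these terms is $O(\ell^{-3/20})$. For smaller $t$ it costs $Ce^{-c\ell^{1/15}}$, because $u\ge\ell^{1/3}$. The range $t>k/2$ is symmetric.

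In Setting I, positivity of $G$ gives $\int X^{-2}\lesssim1/J$. In Setting II, the event that $X$ drops below $t$ during $[t,t+1]$ costs $Ce^{-ct}$. If this never happens, then $\int X^{-2}\lesssim1/\ell$. ∎

Finally, for $k/3\le t\le k-J$, (3.3) and (3.5) give
$$\mathbb E\big[e^{-3G_t};\,G_j\ge d(j)^{1/20}\text{ for }j=\ell,\dots,t\big]\lesssim(|s|+\ell)\,e^{-2t-\alpha s}e^{-d(t)^{1/20}/2}.\tag{3.7}$$

## 4. Convergence of the unvisited set

In this section we work in Setting I and prove the following two results.

**Proposition 4.1.** *Let $D$ be round of large radius $R$.*

*(i) For all $s\ge0$, some centre is unvisited under $\mathbb P^D_{b(k)+s}$ with probability $\lesssim e^{-1.9s}$.*

*(ii) Let $Q$ be a square of centres of side $\asymp Re^{-\ell}$, and let $m=m_x$ for some $x\in Q$. There is a universal $c_*\in(0,\infty)$ such that*
$$\mathbb P^D_{b(m)+s}(Q\text{ is not covered})=(c_*+o(1))\,\#Q\,e^{-2m}\,s\,e^{-2s}.$$
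*Here $R\to\infty$ first, locally uniformly in $s$, and then $\ell\to\infty$, uniformly in $s\ge\ell^2$.*

**Proposition 4.2.** *Let $D$ lie between two discs about $0$ with radii $(1+o(1))R$, and let $a-b(\log R)\to s\in\mathbb R$. Let $U\subset B(0,1/3)$ be a finite union of dyadic squares. Then $\mathbb P^D_a(RU\text{ is covered})$ converges to a limit that depends only on $s$ and $U$.*

Part (i) of Proposition 4.1 follows from Lemmas 3.1 and 3.2 when $s\le k$, and from a union bound when $s>k$. It has the following consequence.

**Lemma 4.3.** *Let $t\le2k/3$ and $w_0\le w\le t/4$. Let $\mathcal P$ be the event that $D_x(t+w_0+1)$ contains two unvisited vertices at distance at least $Ne^{-t-w}$. If an event $\mathcal E$ satisfies $\mathbb P(\mathcal E\mid\mathcal O_x(t))\le e^{Cw+G_t-g}$ with $g\geq0$, then*
$$\mathbb P(\mathcal P\cap\mathcal E)\le t^3e^{C'w-g/4}e^{-2t-\alpha s}.$$

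*Proof.* Put $t'=t+w+3$, and cover $D_x(t+w_0+1)$ by $e^{Cw}$ discs $D_y(t'+w_0)$. The two vertices lie in two of these for which the discs $D_y(t')$ are disjoint. Note that $\alpha(k-t)\ge b(k-t')$. For $G_t>0$, Lemma 2.3(ii) with $u=G_t/10$ and Proposition 4.1(i) give
$$\mathbb P(\mathcal P\mid\mathcal O_x(t))\le e^{Cw}\big(e^{-3G_t}+e^{-cG_t^2/w}\big)\le e^{C'w-3G_t}.$$
The final bound is trivial for $G_t\le0$. A weighted geometric mean with the bound for $\mathcal E$ gives $\mathbb P(\mathcal P\cap\mathcal E\mid\mathcal O_x(t))\le e^{C'w-\alpha G_t-g/4}$. Now apply (3.4). ∎

*Proof of Proposition 4.1(ii).* Put $\Upsilon=\#Q\,e^{-2m}se^{-2s}$. Let $W$ count the good unvisited vertices $x\in Q$ that have no lexicographically earlier unvisited vertex within distance $e^{J-2w(J)}$.

*Upper bound.* Since $s\ge\ell^2$, a failure of the barrier in $Q$ before depth $\ell$ has probability $\lesssim\ell e^{-cs^2/\ell}=o(\Upsilon)$, by (B) and Lemma 2.3(i). By Lemma 3.1, a later failure has probability $O(e^{-A}\Upsilon)$. The first unvisited vertex of $Q$ is counted by $W$, unless it is not good or lies within $e^J$ of $\partial Q$. Lemma 3.2 therefore gives
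$$\mathbb P(Q\text{ not covered})\lesssim\Upsilon,\qquad\mathbb P(Q\text{ not covered})\le\mathbb EW+o(\Upsilon)\tag{4.1}$$
as $\ell,J\to\infty$.

*First moment.* On the good event we have $X_{k-J}\le3J$. Apply Lemma 2.1 at depth $k-J$ with width $w(J)$. Given $\mathcal O_x(k-J)$, a good vertex is counted with probability $(1+o(1))p(X_{k-J})+O(e^{-J^2})$, where $p$ is the corresponding probability for the soup in $D_x(k-J)$.

This domain, recentred at $x$, converges to a fixed bounded domain as $R\to\infty$. So $p$ converges to a function $p_J$. Now combine Lemma 3.3 with (3.2) between the boundary and depth $\ell$. Under Wiener measure, $G_\ell=s+O(\sqrt\ell)$ with Gaussian tails. Also $e^{-a^2/2m_x}=(1+o(1))ke^{-2m-2s}$ for all $x\in Q$. This yields
$$\frac{\mathbb EW}{\Upsilon}=(1+o(1))c_J+o(1),\qquad c_J:=\frac2{\sqrt\pi}\int_{J^{1/3}}^{J^{2/3}}\frac{ve^{2v+2J}}{\sqrt{2J+v}}\,p_J(2J+v)\,dv.\tag{4.2}$$

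*Close pairs.* Let $|x-y|\asymp e^j$, where $J-2w(J)\le j\le k/2+C$. Put $w=w(j)$ and $j'=\max(J,j+2w)$. In $D_x(k-j')$, the Green function is at most $2j'+C$ on the diagonal and is $O(w)$ at $(x,y)$. Hence $\operatorname{cap}\{x,y\}\ge1/(j'+Cw)$.

Apply Lemma 2.1, and average over the Poisson number of visits. With $v=X^x_{k-j'}$ and $G_{k-j'}\ge0$, both vertices are unvisited with conditional probability at most
$$e^{\varepsilon v^2-v^2/(j'+Cw)}\le e^{-4j-3G_{k-j'}+C'w}.$$
By (3.7), the expected number of such pairs of good unvisited vertices is $\lesssim\Upsilon e^{-cj^{1/20}}$. The sum over $j$ is $o(\Upsilon)$.

*Distant pairs.* Take any set $\mathcal S$ of good unvisited vertices in $Q$ with mutual distances above $Ne^{-k/2}$, and its minimal spanning tree. An edge of length in $(Ne^{-t-1},Ne^{-t}]$ joins two squares of a grid of mesh $Ne^{-t-2}$. By minimality, no two such edges join the same pair of squares.

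There are $O(e^{2t-2\ell})$ relevant pairs of squares. To each we apply Lemma 4.3 at depth $t-C$, with bounded $w$. We take $\mathcal E$ to be the event that a vertex in one of the squares has gap at least $g=ct^{1/20}$ at depth $\max(t,\ell)$. The hypothesis on $\mathcal E$ holds by Lemma 2.3(i). Thus
$$\mathbb E\max_{\mathcal S}(\#\mathcal S-1)_+\lesssim e^{-2\ell-\alpha s}\sum_{t\ge\ell-C}t^3e^{-ct^{1/20}}=o(\Upsilon)\quad\text{as }\ell\to\infty.\tag{4.3}$$

*Conclusion.* The two pair estimates give $\mathbb E(W-1)_+=o(\Upsilon)$. By (4.1) and (4.2), the ratio $\mathbb P(Q\text{ not covered})/\Upsilon$ is bounded and equals $(1+o(1))c_J+o(1)$. This ratio does not depend on $J$, so $c_J$ converges to some $c_*<\infty$.

It remains to show that $c_*>0$. Fix a large $J$, and consider all good unvisited vertices of $Q$. The computation (4.2), with $p_J(v)$ replaced by $e^{-v^2/2J}$, shows that their mean number is of order $\Upsilon$. The mean number of ordered pairs of them within distance $CNe^{-k/2}$, including the diagonal, is at most $C_J\Upsilon$.

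By the Cauchy–Schwarz inequality, these vertices occupy on average at least $c'_J\Upsilon$ squares of mesh $2Ne^{-k/2}$, with $c_J'>0$. A fixed proportion of the occupied squares yields a set $\mathcal S$ as above. Letting $\ell\to\infty$ in (4.3) gives $c_*>0$. ∎

*Proof of Proposition 4.2.* Let $\ell$ be large and $w=w(\ell)$. Cut $RU$ into dyadic blocks of side $\asymp Re^{-\ell+w}$, and cut these into dyadic squares of side $\asymp Re^{-\ell-3w}$. Shrink each square by the factor $1-1/\ell$, and discard those within $CRe^{-\ell}$ of the boundary of their block. The discarded region has vanishing relative area. By Lemmas 3.1 and 3.2, it is covered with probability $1-o(1)$.

For a remaining square $Q$ with central vertex $x$, let $t=k-m_x+\ell$. Let $M$ be the number of visits for the annulus $(t,t+w)$. Define
$$Z_Q=\sqrt{2wM}-b(k-t-w),\qquad W_Q=\mathbf 1\{Q\text{ not covered},\ Z_Q\ge\ell^{1/3}\},$$
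$$Y_Q=c_*\,\#Q\,e^{-2(k-t-w)}\,e^{w}Z_Qe^{-2Z_Q}\,\mathbf 1\{Z_Q\ge\ell^{1/3}\}.$$

*The limit for fixed $\ell$.* Each count $M$ has mean exactly $a^2/2w$. The counts are sums over a Poisson number, of order $a^2$, of independent excursions. The summands have uniformly geometric tails, and converge jointly in law by the invariance principle. Also $m_x-\log R$ converges. By the central limit theorem, $(Z_Q)$ converges in law to a Gaussian vector whose entries have mean $2\ell+O(w)$ and variance $\ell+O(w)$. Thus $\mathbb E\exp(-\sum Y_Q)$ has a limit that depends only on $s,U,\ell$.

*Squares with $Z_Q<\ell^{1/3}$.* Raising the soup parameter by a fixed amount $u$ leaves a given unvisited vertex unvisited with probability $e^{-2u+o(1)}$. Use this to compare with Proposition 4.1(ii) in $D_x(t)$ at the value $2\ell^{1/3}$. By Lemma 2.2(ii), for $-\varphi(t)-\ell\le G_t\le2\ell^{1/3}$,
$$\mathbb P\big(Q\text{ not covered},\,Z_Q<\ell^{1/3}\mid\mathcal O_x(t)\big)\lesssim\ell^{1/3}e^{-6w-2G_t}+e^{-\ell^2}.$$
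For smaller $G_t$ this bound is trivial. For larger $G_t$ it holds because $Z_Q<\ell^{1/3}$ has probability at most $e^{-cG_t^2/w}$.

By (3.2) and the ballot bound, $\mathbb E[e^{-2G_t};\mathcal B_t^x]\le C_Ae^{-2\ell}\ell^{1/20-1/2}$. There are $O(e^{2\ell+6w})$ squares, and $1/3+1/20<1/2$. With Lemma 3.1, this gives
$$\mathbb P(RU\text{ covered})=\mathbb P\Big(\sum W_Q=0\Big)+o(1).$$

*Conditional means.* Apply Lemma 2.2(i) twice, with $m=\sqrt{\varepsilon M}$. Up to errors of mean $O(e^{-\ell^2})$, the probability given $\mathcal G$ that $Q$ is not covered lies between its values under $\mathbb P^{M\pm2m}$.

Under these laws, $X_{t+w}-b(k-t-w)$ is asymptotically Gaussian, with mean $Z_Q+O(\sqrt{\varepsilon w})$ and variance $w/2$. Apply Lemma 2.2(ii) at depth $t+w$ with $\eta=\sqrt\varepsilon$, then Proposition 4.1(ii), and integrate out this Gaussian variable. Since $Z_Q\ge\ell^{1/3}\gg w^2$, we get
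$$\mathbb E[W_Q\mid\mathcal G]=(1+o(1))Y_Q$$
up to an error of mean $O(e^{-\ell^2})$.

*Poisson approximation.* The sum of the $Y_Q$ in one block is at most $e^{Cw-\ell^{1/3}}$, and $\mathbb E\sum Y_Q\le e^{Cw}$. For two squares in one block, apply Lemma 4.3 at depth $t-2w$, with $Cw$ in place of $w$ and $\mathcal E=\{Z_Q\ge\ell^{1/3}\}$. The expected total number of such pairs with $W_Q=W_{Q'}=1$ is at most $e^{Cw-\ell^{1/3}/4}$.

Lemma 2.4 now gives $\mathbb P(RU\text{ covered})=\mathbb E\exp(-\sum Y_Q)+o(1)$. The left side does not depend on $\ell$, so it converges. ∎

## 5. Proof of Theorem 1.1

We now work in Setting II. We also write $s$ for its limit, and $\tau$ for the Brownian analogue of the stopping time.

**Proposition 5.1.** *There are universal constants $\zeta\in(2,3)$ and $\bar c\in(0,\infty)$ such that*
$$\mathbb P(\text{no centre is successful})\to\mathbb E\exp\big(-\bar c\,e^{-2s}\mathcal M_\tau(V)\big).$$

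We first deduce the theorem.

*Proof of Theorem 1.1.* Let $r=yn^{1/4}(\log n)^{-1/8}$, $\rho=\lfloor r/\zeta\rfloor$ and $k=\lfloor\log(\sqrt n/\rho)\rfloor$. Pass to a subsequence along which $n/2N^2\to T\in(0,\infty)$. Then $n$ steps correspond to Brownian time $T$, and
$$e^{-2s}=N^4\rho^{-8}k^{-2}\log\rho\to\zeta^8y^{-8}T^{-2}.$$
If $q=\lfloor t/\theta^2\rfloor$, then $\tau\to t$ in probability as $\theta\to0$ and $K\to\infty$.

First take $t<T$. A successful centre then implies $R_n\ge r$, outside an event of small probability. Let $\theta'\to0$, using that the chaos does not charge the grid. Then let $\theta\to0$, $K\to\infty$ and $t\uparrow T$. Monotonicity of $\mathcal M$ and (2.4) give
$$\liminf\mathbb P(R_n\ge r)\ge1-\mathbb E\exp(-\bar c\,\zeta^8y^{-8}Z).$$

For the converse, run the walk for $\lfloor\delta n\rfloor+n$ steps. If the last $n$ steps cover a disc of radius $r$, select one as a function of their increments. Its position is shifted by the independent vector $S_{\lfloor\delta n\rfloor}$. By the central limit theorem, the nearest point of $\rho\mathbb Z^2$ to its centre lies in $NV$, except with a probability that is small when $K$ is large and $\theta'$ is small.

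Taking $t>(1+\delta)T$, and finally $\delta\to0$ and $t\downarrow T$, gives the matching upper bound. The limit does not depend on the subsequence and is continuous in $y$. The theorem follows with $\kappa=\bar c\,\zeta^8$. ∎

The proof of Proposition 5.1 has four steps.

1. Bound the probability of covering a disc early, and of finding two covered discs close together.
2. Compute the first moment, counting one centre in each cluster.
3. Apply the Poisson approximation and identify the intensity.
4. Show that the constant is positive and finite.

We take $J=\ell$ and $w=w(\ell)$, and write $b=b(\log\rho)$, so that $G_k=b-X_k$. A quantity is *negligible* if its upper limit as $k\to\infty$ decays faster than every power of $\ell$. We subdivide the grid into blocks with sides $\asymp Ne^{-\ell+2w}$.

**Step (1).** We begin by proving (3.1).

**Lemma 5.2.** *If the motion is stopped when $X_k^x=b-g$, then $x$ is successful with probability $\lesssim e^{-3g}$, given $\mathcal O_x(k)$.*

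*Proof.* Success implies that $D_x(k+w_0)$ is covered. Apply Proposition 4.1(ii) with fixed large parameters. It gives $c_1>0$ such that a soup in a large disc $D_y(t')$, with parameter at most $b(h_y(y)-t')$, fails to cover $D_y(t'+w_0)$ with probability at least $c_1$.

For $C\le g\le b/2$, place $p=\lceil6g/c_1\rceil$ disjoint discs $D_{y_i}(t')$ in $D_x(k+w_0)$, with $t'-k\lesssim\log g$. Lemma 2.3(ii) with $u=g/2$ bounds the probability by
$$e^{-c_1p}+Cpe^{-cg^2/\log g}\lesssim e^{-6g}.$$
The range $b/2<g\le b$ follows by monotonicity. ∎

Call a centre *high* if $G_k\le H$, where $H\ge1$. Lemma 5.2, (3.3) and (3.5) give
$$\mathbb P(x\text{ good and successful, but not high})\le\ell^Ce^{-H}e^{-2k}.\tag{5.1}$$

**Lemma 5.3.** *The expected number of pairs of good high centres that lie in a common block, at distance at least $\rho e^{\ell-2w}$, is $\lesssim e^{4H-c\ell^{1/20}}$.*

*Proof.* First let $|x-y|\asymp\rho e^j$ with $j\le k^{1/3}$. Put $j'=\max(\ell,j+2w(j))$, and condition on $\mathcal O_x(k-j')$. For both centres to be high, both $X_k^x$ and $X^y_k$ must exceed $v=X^x_{k-j'}$ by
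$$u=G^x_{k-j'}+2j'-H+o(1).$$
In $D_x(k-j')$, the potential of $(\mu^x_k+\mu^y_k)/2$ is at most $\sigma=j+Cw(j)$. By (K), the soup with parameter $v+1$ makes both centres high with probability $\lesssim e^{-4u+4\sigma}$.

If $v\ge k$, the comparison with this soup fails with probability at most $e^{-j^2}$. Also, by (B), $x$ is high with probability at most $e^{-u_+^2/2j'}$. The smaller of these two bounds is $\lesssim e^{-4u}$. If $v<k$, the second bound alone is $\lesssim e^{-4u}$.

Both centres are therefore high with conditional probability at most $e^{-4j-4G_{k-j'}+4H+Cw(j)}$. There are $O(e^{2k+2j})$ such pairs. By (3.7), they contribute $\lesssim e^{4H-cj^{1/20}}$.

Next let $|x-y|\in[Ne^{-t},Ne^{1-t})$ with $t\le k-k^{1/3}$. Write $d=d(t)$, and note that $t\le d^3$. Put $t_1=\max(\ell,t+2)$ and $t_2=t_1+w(d)$. Let $E_x$ be the event that $x$ is high and that $G_j\ge d(j)^{1/20}$ for $j=t_2,\dots,k-\ell$. By (3.2), together with (3.5) when $t_2\le k/2$, the Bessel process satisfies
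$$\mathbb P(E_x\mid G_{t_2}=u)\le d^Ce^{2H-\alpha u-2(k-t_2)}\,\mathbf 1\{u\ge d(t_2)^{1/20}\}.$$
With (3.4), this gives $\mathbb P(E_x)\le d^Ce^{2H-2k}$.

The discs $D_x(t_1)$ and $D_y(t_1)$ are disjoint. So $E_x$ is measurable with respect to the field $\mathcal G$ of the annulus $(t_1,t_2)$ about $y$. In (2.3), only values $v\lesssim t$ contribute to $E_y$, and for these $\varepsilon v^2\lesssim1$. Hence
$$\mathbb P(E_y\mid\mathcal G)\lesssim e^{2H-2(k-t)-cd^{1/20}}.$$
There are $O(e^{4k-2t})$ such pairs. Summing over $j$ and $t$ proves the lemma. ∎

**Step (2).** Let $A_x$ be the event that $x$ is successful and that no lexicographically earlier point of $\rho\mathbb Z^2$ within distance $\rho e^{\ell-2w}$ is successful. This event depends only on the trace in $D_x(k-\ell+w)$.

Consider the soup in $D_x(k-\ell)$ with parameter $\alpha(k-\ell)+s-v$. Let $p(v)$ be the probability of $A_x$, and $p^\circ(v)$ the probability that $x$ is successful. The domain has radius $(1+o(1))R$ with $R=\rho e^\ell$, and the parameter is $b(\log R)-4\ell-v+o(1)$.

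By Proposition 4.2 and inclusion–exclusion, the indicators that given dyadic squares are covered converge jointly in law. For each of the finitely many cells $y+[-\rho/2,\rho/2]^2$ involved in $A_x$, consider the largest radius of a covered disc centred in the cell, divided by $\rho$ and truncated at $4$. These radii are uniformly approximated by functions of the indicators, so they also converge jointly in law.

By Fubini's theorem, we can fix $\zeta\in(2,3)$ that is not an atom of any limiting radius, for all $\ell$ and almost all $v$. Then $p\to p_\ell$ and $p^\circ\to p_\ell^\circ$ almost everywhere. Define
$$c_\ell:=\sqrt{\frac2\pi}\int_{\ell^{1/3}}^{\ell^{2/3}}ve^{2v+2\ell}p_\ell(v)\,dv.$$
Lemma 2.2, Lemma 5.2 and (B) give $p(v)\le p^\circ(v)\le\ell^Ce^{-2v-2\ell}$ for $0\le v\le\ell$. In particular $c_\ell\le\ell^C$.

Now apply Lemma 2.2(ii) with $\eta=\sqrt\varepsilon$, and put $\delta(v)=p^\circ(v-\eta)-p^\circ(v+\eta)+e^{-\ell^2}$. Success is an increasing event. Hence, for a radial stopping time and on $\{G_{k-\ell}=v\}$,
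$$p(v-\eta)-\delta(v)\le\mathbb P(A_x\mid\mathcal O_x(k-\ell))\le p(v+\eta)+\delta(v).$$
Integrate against $ve^{2v+2\ell}dv$ over $[\ell^{1/3},\ell^{2/3}]$. After a change of variables, the shifts by $\eta$ and the term $\delta$ contribute at most $\eta\ell^C$, which is negligible.

Write $\tilde F_\ell$ for $F_\ell$ multiplied by the indicator of (3.6). Lemma 3.3 now gives, for a radial stopping time,
$$\mathbb P(x\text{ good},A_x\mid X_\ell)=\big((1+o(1))c_\ell+\text{negligible}\big)\,e^{-2s-2k}\tilde F_\ell(X_\ell).\tag{5.2}$$

**Step (3).** Keep only the centres at distance at least $2Ne^{-\ell+w}$ from the boundary of their block. The proportion removed is $O(e^{-w})$. Let $W_i$ count the remaining centres of the $i$-th block that are good and satisfy $A_x$. Summing over all remaining centres of that block, put
$$Y_i=c_\ell e^{-2s}\sum_xe^{-2k}\tilde F_\ell(X^x_\ell).$$

By Lemmas 3.1 and 3.2, with probability $1-o(1)$ every successful centre is good, is kept, and is further than $\rho e^\ell$ from $N\partial V$. The first successful centre is then counted. So the probability in Proposition 5.1 equals $\mathbb P(\sum W_i=0)+o(1)$.

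We check the hypotheses of Lemma 2.4. By (3.6) we have $Y_i\le e^{Cw-\ell^{1/3}}$, and by (3.4) we have $\mathbb E\sum Y_i\le\ell^C$. Counted centres are at least $\rho e^{\ell-2w}$ apart. So (5.1) and Lemma 5.3, with $H=w$, show that $\mathbb E\sum(W_i-1)_+$ is negligible.

For the conditional means, use (2.2) for the annulus $(\ell-w,\ell)$ about $x$, noting that $\mathcal F\subset\mathcal G$. If $M\le\ell^3$, expectations given $\mathcal G$ agree with those under $\mathbb P^M$ up to a factor $1+o(1)$, and (5.2) applies. If $M>\ell^3$, condition (3.6) forces a Gamma$(M)$ variable to be $O(\ell^2)$. The contribution of $x$ to either conditional mean is then at most $e^{-2k-c\ell^3}$. Thus Lemma 2.4 applies.

For fixed $\ell$, the variables $X^x_\ell$ converge to their Brownian counterparts jointly with the path. Indeed, crossing numbers of thin annuli converge, and they approximate the local times uniformly in $k$ because the radial path is exactly Brownian. The centres we removed contribute a negligible mean to $\sum Y_i$. Writing $\nu^\tau_\ell(dx)=\tilde F_\ell(X^x_\ell)\,dx$ for Brownian motion stopped at $\tau$, we obtain
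$$\lim_{\ell\to\infty}\limsup_{k\to\infty}\Big|\mathbb P(\text{no centre is successful})-\mathbb E\exp\big(-c_\ell e^{-2s}\nu_\ell^\tau(V)\big)\Big|=0.\tag{5.3}$$

We claim that $\nu_\ell^\tau(V)\to\mathcal M_\tau(V)$ in probability. By (3.2), (3.5) and Gaussian tails,
$$\mathbb E\big[|F_\ell-\tilde F_\ell|(X^x_\ell);\,\mathcal B^x_\ell\big]\le C_A\ell^{1/20-1/2}.$$
Lemma 3.1 and Fatou's lemma show that $\int_V|F_\ell-\tilde F_\ell|(X^x_\ell)\,dx\to0$ in probability for Brownian motion. Take $q=\infty$ and $D=(-K,K)^2$. Since $\theta'$ is arbitrary, Section 2.3 shows that $\nu^{\tau_D}_\ell\to\mathcal M^D$ vaguely off the grid, in probability.

For general $q$, the measures $\nu^\tau_\ell$ and $\nu^{\tau_D}_\ell$ agree outside the $\delta$-neighbourhood of $\beta[\tau,\tau_D]$ as soon as $e^{-\ell}<\delta$. The point $\beta_\tau$ is at distance at least $\theta'$ from $V$. Given the path up to time $\tau$, the expected fraction of $\nu_\ell^\tau(V)$ in that neighbourhood is therefore $O(1/\log(1/\delta))$. Letting $\delta\to0$ proves the claim, because $\partial V$ carries no mass.

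**Step (4).** Fix a subsequential limit $\bar c\in[0,\infty]$ of the universal sequence $(c_\ell)$. By (5.3), it only remains to exclude the values $\infty$ and $0$.

By Lemmas 3.1 and 3.2, the probability that some centre is successful is $O(\Theta)$, which tends to zero as $s\to\infty$. If $\bar c=\infty$, then (5.3) bounds this probability from below by $\mathbb P(\mathcal M_\tau(V)>0)$ for every $s$. The latter is positive when $\theta'$ is small. Hence $\bar c<\infty$.

To exclude $0$, fix a large $\ell$. By Proposition 4.1(i), raising the soup parameter of Step (2) by $6\ell$ makes $x$ successful with probability at least $1/2$, for every $v\le\ell^{2/3}+1$. The likelihood ratio between the two Poisson numbers of visits has second moment at most $e^{C\ell^2/w}$. By the Cauchy–Schwarz inequality, $p^\circ(v)\ge e^{-C\ell^2/w}$, which is much larger than the comparison error $e^{-\ell^2}$.

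Consider one block in $NV$, inside a grid square adjacent to the origin. By (2.2), Lemma 2.2 and Lemma 3.3, the mean number of its good successful centres is bounded below as $k\to\infty$. By (5.1), this remains true for those that are also high, once $H$ is large enough.

The second moment of this number is bounded. Indeed, Lemma 5.3 handles the distant pairs, and each centre has only $O(e^{2\ell})$ others within distance $\rho e^\ell$. So a successful centre exists with probability bounded away from zero, and (5.3) forces $\bar c>0$. This proves Proposition 5.1. ∎
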